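\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bu}{{\bf u}}
\newcommand{\bd}{{\bf d}}
\newcommand{\bm}{{\bf m}}
\newcommand{\bh}{{\bf h}}
\newcommand{\ba}{{\bf a}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\St}{{\mathbb S}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\one}{{\bf 1}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}

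\title[Compressible flow of liquid crystals for every $\gamma>1$]
{Renormalized momentum, global solutions and large-time behavior for the compressible flow of liquid crystals with any $\gamma>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The compressible liquid crystal equations, which contain the isentropic Navier--Stokes equations, are studied on the three-dimensional torus with arbitrary data of finite energy. For every adiabatic exponent $\gamma>1$, the densities of the standard approximations are shown to be strongly compact. The limit is a global solution whose momentum equation holds in a renormalized form without defect measure, and it relaxes to rest and to constant density. The proof rests on a new a priori estimate, obtained by a descending induction on the level of the density.
\end{abstract}

\maketitle

\section{Introduction}

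We study the following model of a compressible nematic liquid crystal on the torus $\Omega=\R^3/\mathbb Z^3$:
\begin{subequations}\label{sys}
\begin{align}
&\rho_t+\Dv(\rho\bu)=0,\label{sysa}\\
&(\rho\bu)_t+\Dv(\rho\bu\otimes\bu)+\nabla\rho^\gamma=\mu\Delta\bu+\nu\nabla\Dv\bu-\lambda\Dv\Sigma,\label{sysb}\\
&\bd_t+\bu\cdot\nabla\bd=\Delta\bd-f(\bd).\label{sysc}
\end{align}
\end{subequations}
The unknowns are the density $\rho\ge0$, the velocity $\bu\in\R^3$ and the director $\bd\in\R^3$. The constants satisfy $\gamma>1$, $\mu,\lambda>0$ and $\nu\ge0$, and
$$\Sigma=(\nabla\bd)^\top\nabla\bd-\Big(\frac12|\nabla\bd|^2+F(\bd)\Big)I_3$$
is the elastic stress. The bulk energy $F$ is smooth, $f=\nabla F$, and we assume that $\bd\cdot f(\bd)\ge0$ for $|\bd|\ge C_0$. The Ginzburg--Landau potential is an example. The initial data $(\rho,\rho\bu,\bd)|_{t=0}=(\rho_0,\bm_0,\bd_0)$ satisfy
\begin{equation}\label{data}
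0\le\rho_0\in L^\gamma,\qquad \bar\rho:=\int_\Omega\rho_0\,dx>0,\qquad \frac{|\bm_0|^2}{\rho_0}\in L^1,\qquad \bd_0\in H^1\cap L^\infty,
\end{equation}
with $\bm_0=0$ where $\rho_0=0$. For $F=0$ and $\bd_0=0$ one obtains the isentropic Navier--Stokes equations, and our results are new in that case as well.

The incompressible version of \eqref{sys} was analyzed by Lin--Liu \cite{LL}. For the compressible system, Wang--Yu \cite{WY} constructed global weak solutions and studied their large-time behavior when $\gamma>\frac32$; see also Liu--Qing \cite{LQ}, and \cite{JJW,LLW} for directors of unit length. The restriction on $\gamma$ comes from the Navier--Stokes theory. Lions \cite{L} treated $\gamma\ge\frac95$ and raised the problem of lowering the exponent. Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} reached $\gamma>\frac32$. Very recently, using determinant estimates in the spirit of Serre \cite{S}, Hong--Peng--Zhu \cite{HPZ} obtained $\gamma>\frac43$ on the torus and Liu--Zhang \cite{LZ} obtained $\gamma>\frac98$ on $\R^3$. The whole range $\gamma>1$ is known under spherical symmetry \cite{JZ} and in two dimensions, where even $\gamma=1$ is allowed \cite{PW,Y}.

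For general three-dimensional flows, these proofs first exclude concentration of $\rho|\bu|^2$, and only then deduce compactness of the density. When $\gamma$ is close to one, the first step is not available. Hu \cite{Hu} estimated the size of the concentration set, and Liu--Zhang \cite{LZ} proved compactness for every $\gamma>1$ under an additional bound on the momentum. Without such a bound one has the dissipative solutions of \cite{AFN}. Their momentum equation contains an unknown stress, which accounts for concentrations and also for possible oscillations of the density.

The aim of this paper is a theory for the whole range $\gamma>1$. We prove, with no additional hypothesis, that the approximate densities are strongly compact and that the limit satisfies
\begin{equation}\label{newton}
\lim_{k\to\infty}\min\{\rho,k\}\,(\bu_t+\bu\cdot\nabla\bu)+\nabla\rho^\gamma=\mu\Delta\bu+\nu\nabla\Dv\bu-\lambda\Dv\Sigma
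\end{equation}
in the sense of distributions. We also determine the large-time behavior of this solution.

Equation \eqref{newton} involves only $(\rho,\bu,\bd)$, and it is equivalent to \eqref{sysb} on any open set where $\rho\bu$ is square integrable. We do not prove that the two are equivalent everywhere. Thus the existence of solutions of the conservative form \eqref{sysb} for $1<\gamma\le\frac98$ remains open. Our results reduce it to one question: whether momentum can enter the limit flow through infinite density. The situation resembles that of the Boltzmann equation, whose renormalized solutions \cite{DL2} are not known to conserve momentum locally. A renormalization of the momentum equation in the velocity variable was used for degenerate viscosities in \cite{LV,BVY}. It relies on a bound for the gradient of the density, which is absent here.

Our starting point is the kinematic identity
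$$\Dv(\bu_t+\bu\cdot\nabla\bu)=(\partial_t+\bu\cdot\nabla)\Dv\bu+\operatorname{tr}(\nabla\bu)^2 .$$
It shows that the acceleration, tested against the gradient of a bounded function of $\rho$, is controlled by $\iint|\nabla\bu|^2$ with no factor of the density. The resulting estimate may be viewed as an $L^1$ version of Hoff's estimate for the acceleration \cite{H}, in the way Constantin's vorticity bound \cite{C} is an $L^1$ version of the enstrophy estimate. To use it, one must divide the momentum equation by the density where the latter is large, and this conflicts with the viscous term because $\rho$ is rough.

We carry out the division in steps. Suppose that the equation is known with the inertia truncated at the level $k$. A test function given by an obstacle problem then controls the oscillation of the density near that level. This control allows us to truncate at the lower level $\e k$. Each step multiplies the error by a constant independent of $\e$, and gains the ratio $\e^{(\gamma-1)/2}$ of the two sound speeds. The induction therefore closes for every $\gamma>1$.

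The paper is arranged as follows. Section 2 contains the energy estimates, the definition of solutions and the main results. Section 3 sets up the truncated equations. Section 4 estimates the oscillation of the density, and Section 5 performs the induction. In Section 6 we remove the artificial pressure, and in Section 7 we treat the large-time behavior.

\section{Energy Estimates and Main Results}

Put
$$\bh=\Delta\bd-f(\bd),\qquad \St=\mu\nabla\bu+\nu(\Dv\bu)I_3-\lambda\Sigma .$$
Since $\Dv\Sigma=(\nabla\bd)^\top\bh$, smooth solutions satisfy
\begin{equation}\label{energy}
E(t)+\int_0^t\!\!\int_\Omega\big(\mu|\nabla\bu|^2+\nu|\Dv\bu|^2+\lambda|\bh|^2\big)\,dx\,ds\le E_0,
\end{equation}
where $E_0$ is the energy of the data and
$$E(t)=\int_\Omega\Big(\frac12\rho|\bu|^2+\frac{\rho^\gamma}{\gamma-1}+\frac\lambda2|\nabla\bd|^2+\lambda F(\bd)\Big)dx .$$
As observed in \cite{WY}, the maximum principle bounds $\bd$, so \eqref{energy} and the Gagliardo--Nirenberg inequality bound $\bd$ in $L^2H^2$ and $\nabla\bd$ in $L^4$ on time intervals of fixed length. The mass is positive and $\rho$ is bounded in $L^\gamma$, so the Poincar\'e inequality gives $\|\bu\|_{H^1}\le C(\|\nabla\bu\|_{L^2}+\|\sqrt\rho\,\bu\|_{L^2})$. Hence
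\begin{equation}\label{window}
\sup_{t\ge0}\int_t^{t+3}\!\!\int_\Omega\big(|\bu|^2+|\nabla\bu|^2+|\St|^2\big)\,dx\,ds\le C .
\end{equation}

We write $\iint$ for integrals in space and time, $\|\cdot\|$ for the space-time $L^2$ norm, and $\|\cdot\|_\infty$ for the supremum norm. We set
$$Dg=g_t+\bu\cdot\nabla g,\qquad D^*g=g_t+\Dv(g\bu),\qquad T_k(z)=\min\{z,k\}.$$
Both operators act on vectors componentwise. The renormalized continuity equation is
\begin{equation}\label{ren}
D^*b(\rho)=\big(b(\rho)-\rho b'(\rho)\big)\Dv\bu
\end{equation}
for $b\in C^1[0,\infty)$ constant near infinity. By approximation it extends to piecewise $C^1$ functions, with $b'$ the right derivative. In particular $D^*T_k(\rho)=k\one_{\{\rho\ge k\}}\Dv\bu$.

If a vector field $\Phi$ has compact support in time and $D^*\Phi\in L^2$, we define
$$\cI[\Phi]=-\iint\bu\cdot D^*\Phi ,$$
which is the weak form of $\iint\Phi\cdot D\bu$. Thus the distribution $T_k(\rho)D\bu$ in \eqref{newton} is given by
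\begin{equation}\label{inertia}
\cI[T_k(\rho)\vp]=-\iint T_k(\rho)\bu\cdot D\vp-\iint k\one_{\{\rho\ge k\}}(\Dv\bu)\,\bu\cdot\vp .
\end{equation}
For a pressure law $p$ we put
\begin{gather*}
P_k(z)=\int_0^z\frac{T_k(s)}s\,p'(s)\,ds,\\
\cM_k(\vp)=\cI[T_k(\rho)\vp]-\iint P_k(\rho)\Dv\vp+\iint\St:\nabla\vp .
\end{gather*}
Note that $P_k$ increases to $p$ as $k\to\infty$. Unless stated otherwise, $p(z)=z^\gamma$.

We call $(\rho,\bu,\bd)$ a \emph{momentum-renormalized solution} of \eqref{sys}--\eqref{data} if the following hold on every finite time interval:
\begin{itemize}
\item $0\le\rho\in C_{weak}L^\gamma$, $\rho\bu\in C_{weak}L^{2\gamma/(\gamma+1)}$, $\bu\in L^2H^1$, $\bd\in L^\infty\cap C_{weak}H^1\cap L^2H^2$, and the initial values are attained;
\item \eqref{sysa}, \eqref{ren} and \eqref{sysc} hold in the sense of distributions;
\item \eqref{newton} holds, that is, $\lim_{k\to\infty}\cM_k(\vp)=0$ for all $\vp\in C_0^\infty((0,\infty)\times\Omega)$;
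\item \eqref{energy} holds for almost every $t$.
\end{itemize}

Throughout the paper we fix
$$\beta=\gamma+15,\qquad \alpha=\frac2{\gamma+1},\qquad \omega=\min\Big\{\frac14,\frac{\gamma-1}2\Big\}.$$
For an interval $J$, let $\cX(J)$ consist of the vector fields $\vp$ with compact support in $J\times\Omega$ which belong to $L^\infty W^{1,r}$ for every finite $r$ and satisfy
$$\|\vp\|_{\cX}:=\|\vp\|_{L^\infty W^{1,4/(1-\alpha)}}+\|\Dv\vp\|_\infty+\|\vp_t\|<\infty .$$
This norm controls $\|\vp\|_\infty$ and $[\vp]_\alpha$, the supremum in time of the spatial $C^\alpha$ seminorm.

\begin{Theorem}\label{T1}
Let $\gamma>1$. For all data \eqref{data}, the system \eqref{sys} has a global momentum-renormalized solution with the following properties.
\begin{enumerate}
\item It is the limit of a subsequence of the artificial-pressure approximations of Proposition \ref{P0} below. Their densities converge strongly in $L^r((0,T)\times\Omega)$ for all $r<\gamma$ and $T<\infty$.
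\item There is a constant $C$ such that, for all $t\ge1$ and $k\ge1$,
\begin{equation}\label{rate}
|\cM_k(\vp)|\le Ck^{-\omega}\|\vp\|_{\cX},\qquad \vp\in\cX((t,t+1)).
\end{equation}
\item There is a positive semidefinite matrix-valued measure $\cR(t)$ such that
\begin{equation}\label{defect}
(\rho\bu)_t+\Dv(\rho\bu\otimes\bu+\cR)+\nabla\rho^\gamma=\Dv\St ,
\end{equation}
and \eqref{energy} remains true with $\frac1{3\beta}\int_\Omega d\operatorname{tr}\cR(t)$ added on the left. In the sense of distributions on $(0,\infty)\times\Omega$,
\begin{equation}\label{flux}
\Dv\cR=-\lim_{k\to\infty}k\one_{\{\rho\ge k\}}(\Dv\bu)\,\bu .
\end{equation}
In particular, \eqref{sysb} holds on every open set where $\rho\bu\in L^2_{loc}$.
\end{enumerate}
\end{Theorem}

For the large-time behavior we assume that the total momentum vanishes, which can be arranged by a Galilean transformation.

\begin{Theorem}\label{T2}
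Let $\int_\Omega\bm_0\,dx=0$ and let $(\rho,\bu,\bd)$ be the solution of Theorem \ref{T1}. As $t\to\infty$,
$$\rho(t)\to\bar\rho\ \text{ in }L^r(\Omega)\text{ for all }r<\gamma,\qquad \int_t^{t+1}\|\bu\|_{H^1}^2\,ds\to0,$$
and the $L^2$ distance from $\bd(t)$ to the set of solutions of $\Delta\bd_s=f(\bd_s)$ tends to zero.
\end{Theorem}

\begin{Remark}
For $\gamma>\frac32$ the classical estimates \cite{FNP,WY} give $\cR=0$, so our solution is also a weak solution in the usual sense. Equation \eqref{defect} is the one that defines dissipative solutions \cite{AFN}. Taken alone, it admits every smooth density at rest as a steady state, with $\cR=(C-\rho^\gamma)I_3$. Equation \eqref{newton} rules out such states.
\end{Remark}

Both theorems follow from the next estimate. It uses no constitutive relation between $\St$ and $\bu$.

\begin{Theorem}\label{T3}
Let $p(z)=z^\gamma+\delta z^\beta$ with $0\le\delta\le1$, and let $J=(t_1,t_2)$ have length at most $3$. Suppose that $0\le\rho\in L^\infty(J;L^\beta)$, $\bu\in L^2(J;H^1)$ and $\St\in L^2(J\times\Omega)$ satisfy
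$$D^*\rho=0,\qquad D^*(\rho\bu)+\nabla p(\rho)=\Dv\St$$
in the sense of distributions. Put $J_k=(t_1+k^{-1/2},t_2-k^{-1/2})$. Then, for $k\ge1$ and $\vp\in\cX(J_k)$,
$$|\cM_k(\vp)|\le Ck^{-\omega}\Big(1+\iint\big(\rho+|\bu|^2+|\nabla\bu|^2+|\St|^2\big)\Big)\|\vp\|_{\cX},$$
where $C$ depends only on $\gamma$.
\end{Theorem}

The hypothesis $\rho\in L^\infty L^\beta$ is purely qualitative, as this norm does not appear in the conclusion. We apply the theorem to the following known approximations.

\begin{Proposition}[{\cite[Sections 3--5]{WY}, following \cite{FNP}}]\label{P0}
For small $\delta>0$, the system \eqref{sys} with pressure $\rho^\gamma+\delta\rho^\beta$ has a distributional solution on $(0,1/\delta)\times\Omega$ with data $(\rho_{0,\delta},\bm_{0,\delta},\bd_0)$, where $\rho_{0,\delta}\to\rho_0$ in $L^\gamma$ and $\bm_{0,\delta}\to\bm_0$ in $L^1$. It satisfies \eqref{ren}, $\rho\in C([0,1/\delta];L^1)$ and $|\bd|\le\max\{C_0,\|\bd_0\|_\infty\}$. It also satisfies \eqref{energy}, with $\frac\delta{\beta-1}\int_\Omega\rho^\beta dx$ added on the left and $E_0+o(1)$ on the right.
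\end{Proposition}

The construction in \cite{WY} is written for Dirichlet conditions, $\nu=0$ and $\gamma>\frac32$. For fixed $\delta$ the required integrability comes from the exponent $\beta$, and the construction applies in the present setting as well. For the periodic Navier--Stokes equations see also \cite{HPZ}.

\section{The Truncated Momentum Equations}

In Sections 3--5 we work under the hypotheses of Theorem \ref{T3}. We may assume that the mass is positive. Since $\rho\in L^2$, equation \eqref{ren} holds by the DiPerna--Lions lemma \cite{DL1}. The letter $C$ denotes constants depending only on $\gamma$, and any further dependence is shown by subscripts. We put
$$\cD=\iint_{J\times\Omega}\big(\rho+|\nabla\bu|^2+|\St|^2\big).$$

\subsection{Material derivatives}
Call a function $g$ \emph{regular} if $g\in L^\infty$, $g_t\in L^2$ and $\nabla g\in L^\infty L^3$. Then $Dg\in L^2$, and the usual chain rule applies. If $m$ is bounded and $D^*m\in L^2$, mollifying $g$ shows that
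\begin{equation}\label{product}
D^*(mg)=gD^*m+mDg .
\end{equation}
Fix an even mollifier $\eta\ge0$ supported in the unit ball. The symbol $O(g)$ stands for a field bounded pointwise by $Cg$.

\begin{Lemma}\label{L31}
\begin{enumerate}
\item If $m$ is bounded and $D^*m\in L^2$, then $\eta*m$ is regular and
$\|D(\eta*m)\|\le\|D^*m\|+C\|m\|_\infty\|\nabla\bu\|$.
\item If $g$ and $\nabla g$ are regular, then
$$D\nabla g=\nabla Dg+O(|\nabla g||\nabla\bu|),\qquad D^*\Delta g=\Delta Dg+\Dv O(|\nabla g||\nabla\bu|).$$
\item If $M$ is a regular matrix field with compact support in time and $D^*\Dv M\in L^2$, then
$$|\cI[\Dv M]|\le C\|\nabla\bu\|\big(\|DM\|+\|M\|_\infty\|\nabla\bu\|\big).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from
$$D(\eta*m)(x)=\eta*D^*m(x)+\int\nabla\eta(x-y)\cdot(\bu(x)-\bu(y))\,m(y)\,dy .$$
Parts (2) and (3) follow from the identities
$$D\partial_jg=\partial_jDg-\partial_j\bu\cdot\nabla g,\qquad D^*\partial_jg=\partial_j(Dg+g\Dv\bu)-\Dv(g\,\partial_j\bu).\qedhere$$
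\end{proof}

\subsection{The induction step}
To a density level $k$ we attach a speed, a length and a norm:
$$c_k=\sqrt{p(k)/k},\qquad r_k=\frac1{\sqrt{kp(k)}},\qquad |\vp|_k=\|\vp\|_\infty+r_k^\alpha[\vp]_\alpha+r_k\|\Dv\vp\|_\infty .$$
Here $c_k$ is comparable to the speed of sound, and $r_k$ is the length below which viscosity dominates inertia.

Consider a weight $0\le w\le1$ and a pressure of the form
$$\pi=p(T_k(\rho))+\Pi,\qquad 0\le\Pi\in L^1,\qquad \Pi=0\ \text{ on }\{\rho<k\}.$$
We say that $(\pi,w)$ satisfies the \emph{equation of level $k$ with errors $(A,B)$} if the functional
$$\cE(\vp)=\cI[T_k(\rho)\vp]-\iint\pi\Dv\vp+\iint w\St:\nabla\vp$$
obeys
\begin{equation}\label{level}
|\cE(\vp)|\le\frac1{c_k}\Big(A|\vp|_k+B\big\|\sqrt{T_k(\rho)/k}\,D\vp\big\|\Big),\qquad \vp\in\cX(J_k).
\end{equation}

\begin{Proposition}\label{Pstep}
Let $0<\e\le\frac14$ and $\e k\ge1$. Suppose that $(\pi,w)$ satisfies the equation of level $k$ with errors $(A,B)$, and put
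$$\pi'=P_{\e k}(T_k(\rho))+\e\Pi .$$
Then there is a function $0\le\vt\le1$ with $\iint(1-\vt)\le C_\e\cD/k$ such that $(\pi',\vt w)$ satisfies the equation of level $\e k$ with errors
$$A'=\frac{c_{\e k}}{c_k}\big(C_1A+C_\e(\cD+B^2)\big),\qquad B'=\frac{c_{\e k}}{c_k}\big(C_1B+C_\e\sqrt\cD\big).$$
The constant $C_1$ depends only on $\gamma$, and not on $\e$.
\end{Proposition}

\subsection{Rescaling}\label{scaling}
To prove the proposition, we measure
$$x,\ t,\ \rho,\ \bu\quad\text{in units of}\quad r_k,\ 1/p(k),\ k,\ c_k,$$
and all pressures and stresses in units of $p(k)$. The equations keep their form. We integrate with respect to $p(k)^2$ times the original Lebesgue measure, and multiply $\cE$ by $c_k$. Functions are regarded as periodic on $\R^3$, and no constant below depends on the period.

The new pressure law is a convex combination of $z^\gamma$ and $z^\beta$. Hence it is convex, $p(z)/z$ increases, and
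\begin{equation}\label{plaw}
p(1)=1,\qquad zp'(z)\le\beta p(z),\qquad p'(z)\le2^\beta p'(z/2).
\end{equation}
We write
$$\vr=\min\{\rho,1\},\qquad q=p(\vr),\qquad \pi=q+\Pi,\qquad Z=\cD+B^2 .$$
Then $\|\nabla\bu\|^2+\|\St\|^2\le\cD$, and \eqref{level} becomes
\begin{equation}\label{level1}
|\cE(\vp)|\le A\big(\|\vp\|_\infty+[\vp]_\alpha+\|\Dv\vp\|_\infty\big)+B\|\sqrt\vr\,D\vp\| .
\end{equation}

Choose a smooth cutoff $0\le\zeta(t)\le1$ supported in $J_k$ and equal to $1$ on $J_{\e k}$. The endpoints of these intervals were at least $k^{-1/2}$ apart, so in the new units we can take $|\zeta'|\le Ck^{1/2}/p(k)$. Also $\|\vr\|^2\le p(k)^2\cD/k$. Therefore
\begin{equation}\label{zeta}
\|\zeta'\|_\infty\|\vr\|\le C\sqrt\cD .
\end{equation}
These units are used until the end of the proof of Proposition \ref{Pstep}.

\section{The Oscillation of the Density}

We look for a test function $\psi$ such that $\vr\psi$ is a divergence, so that Lemma \ref{L31}(3) controls the inertia. The pressure term should have a sign, and $\psi$ should ignore regions of very low density. An obstacle problem provides all of this.

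\begin{Lemma}\label{L41}
For every $\ell>0$ there is a function $\sigma=\sigma_\ell$, with $\frac\e4\le\sigma\le1$, such that $\sigma$ and $\psi=\ell^2\nabla\sigma$ are regular, $\zeta\psi\in\cX(J_k)$, and, with $\cU=\{\sigma>\frac\e4\}$,
\begin{gather}
\Dv\psi=(\sigma-\vr)\one_\cU,\qquad \vr\le\tfrac\e4\ \text{ a.e. outside }\cU,\label{obs1}\\
\|\psi\|_\infty\le C\ell,\qquad[\psi]_\alpha\le C\ell^{1-\alpha},\label{obs2}\\
\|\sigma-\tfrac\e4\|+\ell^{-1}\|\psi\|\le C\|\vr\|,\qquad \|D\sigma\|+\ell^{-1}\|D\psi\|\le C\sqrt\cD .\label{obs3}
\end{gather}
\end{Lemma}

\begin{proof}
Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. At each time solve the monotone equation
\begin{equation}\label{pen}
s+\tfrac\e4H(ns)-\ell^2\Delta s=\vr .
\end{equation}
The maximum principle gives $0\le s\le1$, so $|\ell^2\Delta s|\le2$. Elliptic estimates on balls of radius $\ell$ bound $s$ in $L^\infty W^{2,r}$ for all finite $r$, and give \eqref{obs2} for $\ell^2\nabla s$. Testing with $s$ gives $\|s\|+\ell\|\nabla s\|\le C\|\vr\|$.

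The solution map of \eqref{pen} is Lipschitz from $H^{-1}$ to $H^1$, uniformly in $n$, and $\vr_t\in L^2H^{-1}$. Hence $s_t$ is bounded in $L^2H^1$, and $s,\nabla s$ are regular. Applying $D^*$ to \eqref{pen} and using Lemma \ref{L31}(2), we get
$$\big(1+\tfrac\e4nH'(ns)\big)Ds-\ell^2\Delta Ds=O(|\nabla\bu|)+\ell\Dv O(|\nabla\bu|).$$
We test with $Ds\in L^2H^1$ and obtain $\|Ds\|+\ell\|D\nabla s\|\le C\|\nabla\bu\|$.

As $n\to\infty$, the solutions converge at each time to the unique solution $s\ge0$ of the obstacle problem
$$s+\tfrac\e4H_\infty-\ell^2\Delta s=\vr,\qquad 0\le H_\infty\le1,\qquad H_\infty=1\ \text{ on }\{s>0\}.$$
Put $\sigma=s+\frac\e4$. Since $\Delta s=0$ a.e. on $\{s=0\}$, we have \eqref{obs1}. It implies $(1-\ell^2\Delta)\sigma\le1$, so $\sigma\le1$. The other bounds pass to the limit.
\end{proof}

Define
$$V_\ell=\iint\zeta\Big(\Pi(1-\sigma)+(q-p(\sigma))(\vr-\sigma)\one_\cU+\ell^2p'(\sigma)|\nabla\sigma|^2\Big).$$
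All three terms are nonnegative.

\begin{Lemma}\label{L42}
If $0<\ell\le L$, then $V_\ell\le C(1+\ell)A+C_{\e,L}Z$.
\end{Lemma}

\begin{proof}
Because $p$ is convex and $\sigma\ge\frac\e4$, we have
\begin{equation}\label{coerc}
\iint\zeta\big((\vr-\sigma)^2\one_\cU+\ell^2|\nabla\sigma|^2\big)\le C_\e V_\ell .
\end{equation}
Write $\pi=\Pi+(q-p(\sigma))+p(\sigma)$, and recall that $\vr=1$ where $\Pi>0$. By \eqref{obs1} and an integration by parts, $-\iint\zeta\pi\Dv\psi=V_\ell$. Thus
$$V_\ell=\cE(\zeta\psi)-\iint\zeta w\St:\nabla\psi-\cI[\vr\zeta\psi].$$
By \eqref{level1}, \eqref{zeta} and Lemma \ref{L41}, the first term is at most $C(1+\ell)A+C\ell B\sqrt\cD$. Since $\psi$ is a gradient, $\|\zeta\nabla\psi\|=\|\zeta\Dv\psi\|$. By \eqref{coerc}, the second term is then at most $C_\e\sqrt{\cD V_\ell}$.

For the third term, note that $\psi=0$ outside $\cU$. Hence $\vr\psi=(\sigma-\Dv\psi)\psi$, and $\vr\zeta\psi$ is the divergence of the Maxwell-type tensor
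$$M=\zeta\Big[\frac12\Big(\ell^2\sigma^2-\frac{\ell^2\e^2}{16}+|\psi|^2\Big)I_3-\psi\otimes\psi\Big].$$
Lemma \ref{L41} and \eqref{zeta} give $\|M\|_\infty\le C\ell^2$ and $\|DM\|\le C\ell^2\sqrt\cD$. By Lemma \ref{L31}(3), $|\cI[\vr\zeta\psi]|\le C\ell^2\cD$. Since $V_\ell$ is finite, Young's inequality completes the proof.
\end{proof}

We record two consequences in which the dependence on $\e$ is explicit. Let
$$G_\ell(x)=\frac{e^{-|x|/\ell}}{4\pi\ell^2|x|}$$
be the kernel of $(1-\ell^2\Delta)^{-1}$. For $a,b\in[0,1]$ put
$$\Lambda(a,b)=\frac{(a-b)^2}{\max\{a,b\}}\ \text{ if }\max\{a,b\}>p(\e),\qquad\Lambda(a,b)=0\ \text{ otherwise.}$$

\begin{Lemma}\label{L43}
We have
\begin{gather}
\iint\zeta\,\Pi\;G_\ell*(1-\vr)\le2V_\ell,\label{top}\\
\iint\zeta\,\Lambda\big(q(x),q(x+y)\big)\le C\e^{-1}V_1\qquad\text{for }|y|\le2 .\label{hell}
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{obs1}, $(1-\ell^2\Delta)(1-\sigma)\ge\frac12(1-\vr)$. Hence $1-\sigma\ge\frac12G_\ell*(1-\vr)$, which gives \eqref{top}.

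Let $\Psi(z)=\int_0^z\sqrt{p'(s)}\,\one_{\{s>\e/4\}}ds$ and take $\ell=1$. The Cauchy--Schwarz inequality and \eqref{obs1} give
$$\iint\zeta\big(|\Psi(\vr)-\Psi(\sigma)|^2+|\nabla\Psi(\sigma)|^2\big)\le V_1 .$$
So $\iint\zeta|\Psi(\vr(x))-\Psi(\vr(x+y))|^2\le CV_1$ for $|y|\le2$. If $z>\e$ and $0\le z'<z$, then
$$p(z)-p(z')\le p'(z)(z-z'),\qquad\Psi(z)-\Psi(z')\ge\tfrac12\sqrt{p'(z/2)}\,(z-z').$$
With \eqref{plaw}, this yields $\Lambda(p(z),p(z'))\le C\e^{-1}|\Psi(z)-\Psi(z')|^2$, and \eqref{hell} follows.
\end{proof}

\section{Lowering the Truncation Level}

Fix $\vp\in\cX(J_{\e k})$. Until Proposition \ref{Pstep} is proved, integrals and norms are taken over $J_{\e k}$, where $\zeta=1$. We shall test \eqref{level1} with $\vt\vp+\xi$. The multiplier $\vt$ produces the new pressure, and the corrector $\xi$ produces the new inertia.

\subsection{The multiplier}
Define $\chi:[0,1]\to[\e,1]$ by $\chi(p(z))=\min\{1,\e/z\}$, and let $Q(a)=\int_0^a\chi$. Then
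$$T_\e(\rho)=\vr\,\chi(q),\qquad\pi'=Q(q)+\e\Pi .$$
The function $\chi$ is Lipschitz and nonincreasing, it equals $1$ on $[0,p(\e)]$, and $a\chi(a)$ is nondecreasing. Set
$$\bar q=\eta*q,\qquad\vt=\eta*\chi(\bar q),\qquad\Gamma=\one_{\{|x|<2\}}.$$
Clearly $\e\le\vt\le1$ and $|\nabla\vt|\le C$. By \eqref{ren} and Lemma \ref{L31}(1), $\vt$ is regular and $\|D\vt\|\le C_\e\sqrt\cD$. Moreover $1-\vt\le C_\e\,\eta*\eta*\vr$, which in the original units gives the bound on $\iint(1-\vt)$ in Proposition \ref{Pstep}.

From $a\chi(a)\le\e$ we get $\chi(a)-\e\le1-a$. Since $1-q\le\beta(1-\vr)$,
\begin{equation}\label{sat}
0\le\chi(q)-\e\le C(1-\vr),\qquad(\vt-\e)+|\nabla\vt|\le C\,\Gamma*(1-\vr).
\end{equation}

\begin{Lemma}\label{L51}
With $|\vp|_*=\|\vp\|_\infty+\e^{-1}([\vp]_\alpha+\|\Dv\vp\|_\infty)$, we have
\begin{gather}
\|\nabla\vt\|^2+\|\vt-\chi(q)\|^2+\iint_{\{\vr\le3\e/4\}}(1-\vt)\le C_\e V_1,\label{mult1}\\
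\Big|\iint\pi\Dv(\vt\vp)-\iint\pi'\Dv\vp\Big|\le CV_1|\vp|_* .\label{mult2}
\end{gather}
\end{Lemma}

\begin{proof}
The gap between the concave function $Q$ and its tangent at $b$ is
$$R(a,b)=Q(b)+\chi(b)(a-b)-Q(a)=\int_a^b(\chi(s)-\chi(b))\,ds\ge0 .$$
We claim that, for each $a$, there is a convex function of $b$ lying between $R(a,b)$ and $\Lambda(a,b)$. Indeed, $R(a,b)\le|a-b||\chi(a)-\chi(b)|$, and the monotonicity of $s\chi(s)$ gives $\chi(s)-\chi(s')\le1-s/s'$ for $s<s'$. If $a>p(\e)$, we take $\Lambda(a,\cdot)$ itself. If $a\le p(\e)$, we take $(b-a)(1-p(\e)/b)_+$. Both functions are convex.

Write $R(x,y)$ for $R(q(x),\bar q(y))$. Jensen's inequality gives
$$R(x,y)\le\int\eta(y-y')\,\Lambda(q(x),q(y'))\,dy' .$$
By \eqref{hell},
\begin{equation}\label{W}
W:=\iint\Big(\int_{|x-y|<1}R(x,y)\,dy\Big)\le C\e^{-1}V_1 .
\end{equation}
Since $\chi$ is monotone and Lipschitz, $|\chi(a)-\chi(b)|^2\le C_\e R(a,b)$. Also $1-\chi(b)\le C_\e R(a,b)$ when $a\le p(3\e/4)$. Now $\vt-\chi(q)$ and $\nabla\vt$ are the integrals in $y$ of $\chi(\bar q(y))-\chi(q(x))$ against $\eta(x-y)$ and $\nabla\eta(x-y)$. So \eqref{mult1} follows from \eqref{W}.

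For \eqref{mult2}, observe that $R(x,y)$ differs from $\chi(\bar q(y))q(x)-Q(q(x))$ by a function of $y$ alone. Hence, at each time,
\begin{equation}\label{chain}
\int\big(q\Dv(\vt\vp)-Q(q)\Dv\vp\big)dx=\int\!\!\int R(x,y)\Dv_x\big(\eta(x-y)\vp(x)\big)\,dx\,dy .
\end{equation}
We expand the last divergence as
$$\eta(x-y)\Dv\vp(x)+\nabla\eta(x-y)\cdot(\vp(x)-\vp(y))+\nabla\eta(x-y)\cdot\vp(y).$$
After integration in time, the first two terms contribute at most $CW(\|\Dv\vp\|_\infty+[\vp]_\alpha)$. For the third, put
$$j(y)=\int R(x,y)\eta(x-y)\,dx=Q(\bar q(y))-\eta*Q(q)(y).$$
Then $\int R(x,y)\nabla\eta(x-y)\,dx=-\nabla j(y)$. So the third term contributes $\iint j\Dv\vp$, which is bounded by $CW\|\Dv\vp\|_\infty$.

Finally, \eqref{sat}, \eqref{top} and $\Gamma\le CG_1$ give
$$\Big|\iint\Pi\Dv\big((\vt-\e)\vp\big)\Big|\le CV_1\big(\|\vp\|_\infty+\|\Dv\vp\|_\infty\big).$$
Together with \eqref{W} and \eqref{chain}, this proves \eqref{mult2}.
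\end{proof}

\subsection{The corrector}
The multiplier leaves a mismatch in the inertia, namely
$$m=T_\e(\rho)-\vr\vt=\vr\,(\chi(q)-\vt),\qquad|m|\le\vr .$$
Let $L\ge1$ be a length to be chosen. At each time we solve the Brinkman-type equation
\begin{equation}\label{brink}
\vr\,\xi-L^2\Delta\xi=m\vp .
\end{equation}
The operator is coercive on $H^1$, uniformly in time, since the mass is positive and $\rho\in L^\infty L^\beta$. We use this fact only qualitatively.

\begin{Lemma}\label{L52}
The fields $\xi$ and $\nabla\xi$ are regular, $\xi\in\cX(J_{\e k})$, and
\begin{gather}
\|\xi\|_\infty+L\|\nabla\xi\|_\infty\le C\|\vp\|_\infty,\qquad\|\nabla\xi\|\le C_\e\sqrt{V_1}\,\|\vp\|_\infty,\label{cor1}\\
\|\sqrt\vr\,D\xi\|+L\|D\nabla\xi\|\le C\|\sqrt\vr\,D\vp\|+C_\e\sqrt\cD\,\|\vp\|_\infty .\label{cor2}
\end{gather}
\end{Lemma}

\begin{proof}
Since $|m|\le\vr$, the maximum principle gives $|\xi|\le\|\vp\|_\infty$. Then $|L^2\Delta\xi|\le2\|\vp\|_\infty$, so $\xi\in L^\infty W^{2,r}$ for all finite $r$ and $L|\nabla\xi|\le C\|\vp\|_\infty$. Testing \eqref{brink} with $\xi$ and using \eqref{mult1} completes \eqref{cor1}.

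The time derivatives of $\vr$ and $m\vp$ lie in $L^2H^{-1}$, and $\xi$ is Lipschitz in space. Difference quotients in \eqref{brink} therefore give $\xi_t\in L^2H^1$. Applying $D^*$ and using \eqref{product} and Lemma \ref{L31}(2), we find
$$\vr D\xi-L^2\Delta D\xi=mD\vp+\vp D^*m-\xi D^*\vr+L\Dv O(\|\vp\|_\infty|\nabla\bu|).$$
Here
$$D^*\vr=\one_{\{\rho\ge1\}}\Dv\bu,\qquad D^*m=\e\one_{\{\rho\ge\e\}}\Dv\bu-\vt D^*\vr-\vr D\vt .$$
Both are bounded by $C\sqrt\vr\,(|\nabla\bu|+|D\vt|)$. Testing with $D\xi$ proves \eqref{cor2}.
\end{proof}

It remains to bound the work of the pressure on $\xi$. This is where $L$ must be large.

\begin{Lemma}\label{L53}
There is $L=L(\e)$ such that
$$\Big|\iint\pi\Dv\xi\Big|\le(CA+C_\e Z)\|\vp\|_\infty .$$
\end{Lemma}

\begin{proof}
We may assume that $\|\vp\|_\infty=1$.

\emph{Step 1: the part $\Pi$.} We have $(1-L^2\Delta)\xi=m\vp+(1-\vr)\xi$. By \eqref{sat}, the right side is bounded by $C(1-\vr)+C\,\Gamma*(1-\vr)$. The formula for $G_\ell$ gives
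$$|\nabla G_L|*\Gamma\le C|\nabla G_L|,\qquad|\nabla G_L|=\frac1LG_L+\frac1{L^2}\int_0^LG_\ell\,d\ell .$$
So $|\nabla\xi|\le C|\nabla G_L|*(1-\vr)$. By \eqref{top} and Lemma \ref{L42},
\begin{equation}\label{press1}
\iint\Pi|\nabla\xi|\le\frac CL\sup_{\ell\le L}V_\ell\le CA+C_{\e,L}Z .
\end{equation}

\emph{Step 2: a dual problem.} Let $\ba$ solve $\vr\,\ba-L^2\Delta\ba=\nabla q$. Then
\begin{equation}\label{dual}
\iint q\Dv\xi=-\iint m\vp\cdot\ba .
\end{equation}
We claim that $|\ba|\le C/L$. By scaling it suffices to consider $L=1$. The field $\tilde\ba=\ba-\nabla G_1*q$ solves
$$(\vr-\Delta)\tilde\ba=(1-\vr)\nabla G_1*q .$$
Since $q\le\vr$, the right side is bounded by $|\nabla G_1|*\vr$. Put $c=\int_{\R^3}|\nabla G_1|$, and let $N$ be the decaying solution of $\Delta N=|\nabla G_1|-c\,\delta_0$ in $\R^3$. By Newton's theorem for radial functions, $N$ is nonnegative and decays exponentially, so it is integrable. The bounded function $v=c+\|N\|_{L^1}-N*\vr\ge c$ satisfies
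$$(\vr-\Delta)v\ge c\vr+\Delta N*\vr=|\nabla G_1|*\vr .$$
Thus $|\tilde\ba|\le v$, and the claim follows.

\emph{Step 3: a local $L^2$ bound for $\ba$.} Take $\sigma$ and $\cU$ from Lemma \ref{L41} with $\ell=L$. Let $\theta=\min\{1,4\sigma/\e-1\}$, which vanishes outside $\cU$ and equals $1$ where $\sigma\ge\frac\e2$. By \eqref{coerc},
$$U:=\|\nabla\theta\|+\|\nabla\sigma\|+L^{-1}\|(\vr-\sigma)\one_\cU\|\le C_\e L^{-1}\sqrt{V_L}.$$
Test the equation for $\ba$ with $\theta^2\ba$. Its right side becomes
$$\iint\theta^2\nabla p(\sigma)\cdot\ba-\iint(q-p(\sigma))\Dv(\theta^2\ba).$$
Using $|\ba|\le C/L$ and $|q-p(\sigma)|\le\beta|\vr-\sigma|$, we obtain
$$\|\sqrt\vr\,\theta\ba\|^2+L^2\|\theta\nabla\ba\|^2\le CU\big(\|\theta\ba\|+L\|\theta\nabla\ba\|+U\big).$$
Since $\sigma\ge\frac\e4$, we have $1\le C_\e(\vr+|\vr-\sigma|^2)$, and so $\|\theta\ba\|^2\le C_\e(\|\sqrt\vr\,\theta\ba\|^2+U^2)$. It follows that
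\begin{equation}\label{aL2}
\|\theta\ba\|\le C_\e L^{-1}\sqrt{V_L}.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{mult1}, $\|m\|^2\le C_\e V_1$. The set $\{\sigma<\frac\e2,\ \vr>\frac{3\e}4\}$ lies in $\cU$, and by \eqref{coerc} its measure is at most $C_\e V_L$. On $\{\vr\le\frac{3\e}4\}$ we have $|m|\le1-\vt$. Using \eqref{mult1} again,
$$\iint_{\{\sigma<\e/2\}}|m|\le C_\e\big(V_1+\sqrt{V_1V_L}\big).$$
In \eqref{dual} we use $|\ba|\le C/L$ where $\sigma<\frac\e2$, and \eqref{aL2} elsewhere. With Lemma \ref{L42},
\begin{align*}
\Big|\iint q\Dv\xi\Big|&\le\frac{C_\e}L\big(V_1+\sqrt{V_1V_L}\big)\\
&\le\frac{C_\e}{\sqrt L}\Big(V_1+\frac{V_L}L\Big)\le\frac{C_\e}{\sqrt L}A+C_{\e,L}Z .
\end{align*}
Choose $L$ so that the coefficient of $A$ is at most $1$, and add \eqref{press1}.
\end{proof}

\subsection{Proof of Proposition \ref{Pstep}}
Let $\tilde\vp=\vt\vp+\xi$. By \eqref{brink}, $T_\e(\rho)\vp=\vr\tilde\vp-L^2\Delta\xi$. The functional $\cE'$ associated with $(\pi',\vt w)$ is therefore
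\begin{align*}
\cE'(\vp)={}&\cE(\tilde\vp)-\cI[L^2\Delta\xi]-\iint w\St:(\vp\otimes\nabla\vt+\nabla\xi)\\
&+\iint\big(\pi\Dv(\vt\vp)-\pi'\Dv\vp\big)+\iint\pi\Dv\xi=\sum_{i=1}^5I_i .
\end{align*}
By \eqref{level1}, the bounds on $\vt$, and Lemma \ref{L52},
$$|I_1|\le CA|\vp|_*+CB\|\sqrt\vr\,D\vp\|+C_\e B\sqrt\cD\,\|\vp\|_\infty .$$
By Lemma \ref{L31}(3) with $M=L^2\nabla\xi$, and Lemma \ref{L52},
$$|I_2|\le C_\e\sqrt\cD\,\|\sqrt\vr\,D\vp\|+C_\e\cD\|\vp\|_\infty .$$
By \eqref{mult1} and \eqref{cor1},
$$|I_3|\le C_\e\sqrt{\cD V_1}\,\|\vp\|_\infty\le(V_1+C_\e\cD)\|\vp\|_\infty .$$
The terms $I_4$ and $I_5$ are estimated in \eqref{mult2} and Lemma \ref{L53}. Since $V_1\le CA+C_\e Z$, we conclude that
$$|\cE'(\vp)|\le(C_1A+C_\e Z)|\vp|_*+(C_1B+C_\e\sqrt\cD)\|\sqrt\vr\,D\vp\| .$$

We now return to the original units. Because $r_{\e k}/r_k\ge\e^{-(\gamma+1)/2}=\e^{-1/\alpha}$, the quantity $|\vp|_*$ is at most $|\vp|_{\e k}$. Also $T_k(\rho)/k\le T_{\e k}(\rho)/(\e k)$. This is the asserted estimate. \qed

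\subsection{Proof of Theorem \ref{T3}}
Let $C_\e\ge1$ be the constant of Proposition \ref{Pstep}, and put $Y=A+C_\e B^2$ and $C_2=1+2C_1^2$. Since $c_{\e k}\le c_k$, the proposition gives
\begin{equation}\label{rec}
\frac{Y'}{c_{\e k}}\le C_2\frac Y{c_k}+C'_\e\frac{\cD}{c_k}.
\end{equation}
Fix $\e\le\frac14$ with $C_2\e^\omega\le\frac12$. This choice depends only on $\gamma$.

We start at the level $K=k\e^{-n}$ with $\pi=p(\rho)$ and $w=1$. By mollification, the momentum equation holds for test functions in $\cX(J)$. Subtracting it and using \eqref{inertia}, we find
$$\cE(\vp)=\iint(\rho-K)_+\bu\cdot D\vp-\iint K\one_{\{\rho\ge K\}}(\Dv\bu)\,\bu\cdot\vp .$$
So the equation of level $K$ holds with
$$A=c_K\tau_K\|\Dv\bu\|,\qquad B=c_K\tau_K,\qquad\tau_K=\|\rho\bu\one_{\{\rho\ge K\}}\| .$$
Let $\tilde C$ denote constants which may depend on the solution but not on $K$. Then
$$\tau_K\le\|\rho\one_{\{\rho\ge K\}}\|_{L^\infty L^3}\|\bu\|_{L^2L^6}\le\tilde CK^{1-\beta/3}.$$
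Since $c_K\le2K^{(\beta-1)/2}$ and $\beta\ge15$, the initial error satisfies $Y/c_K\le\tilde C/K$.

Apply Proposition \ref{Pstep} $n$ times. We arrive at the equation of level $k$ with
$$\pi_n=\int_0^\rho\frac{T_k(s)}{T_K(s)}\,p'(s)\,ds,\qquad\iint(1-w_n)\le\frac{C\cD}k .$$
By \eqref{rec} and $c_z\ge z^\omega$ for $z\ge1$, its errors satisfy
$$\frac{Y_n}{c_k}\le\tilde C(C_2\e)^n+C\cD k^{-\omega}\sum_{i\ge0}(C_2\e^\omega)^i\le\tilde C2^{-n}+C\cD k^{-\omega}.$$
For $k\ge1$ we have $|\vp|_k\le C\|\vp\|_\cX$ and $\|D\vp\|\le C(1+\|\bu\|_{L^2H^1})\|\vp\|_\cX$. Moreover
$$\Big|\iint(1-w_n)\St:\nabla\vp\Big|\le C(\cD/k)^{1/4}\cD^{1/2}\|\vp\|_\cX .$$
Finally $\pi_n\to P_k(\rho)$ in $L^1$ by dominated convergence. Letting $n\to\infty$ removes $\tilde C$ and proves the theorem. \qed

\section{Vanishing Artificial Pressure Limit}

Let $(\rho_n,\bu_n,\bd_n)$ be the solutions of Proposition \ref{P0} for a sequence $\delta_n\to0$, and let $\cM_k^n$ be their functionals. They satisfy the bounds of Section 2 uniformly. Theorem \ref{T3} and a partition of unity in time show that, for every interval $J\Subset(0,\infty)$ and all large $n$,
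\begin{equation}\label{unif}
|\cM_k^n(\vp)|\le C_Jk^{-\omega}\|\vp\|_\cX,\qquad\vp\in\cX(J),\quad k\ge k_J .
\end{equation}
If $J=(t,t+1)$ with $t\ge1$, then $k_J=1$, and $C_J$ is independent of $t$ by \eqref{window}.

We work on an arbitrary interval $(0,T)$ and pass to subsequences without comment. Constants may now depend on the data and on $T$. An overline denotes a weak limit.

\subsection{The director and the velocity}
The uniform bounds and the equations give
\begin{gather*}
\rho_n\to\rho\ \text{ in }C_{weak}L^\gamma,\qquad\rho_n\bu_n\to\bm\ \text{ in }C_{weak}L^{2\gamma/(\gamma+1)},\\
\bu_n\rightharpoonup\bu\ \text{ in }L^2H^1,\qquad\bd_n\rightharpoonup\bd\ \text{ in }L^2H^2 .
\end{gather*}
Since $\partial_t\bd_n$ is bounded in $L^{4/3}$, the Aubin--Lions lemma gives $\bd_n\to\bd$ in $L^2H^1\cap CL^2$. As in \cite{WY}, the limit solves \eqref{sysc}, and $\Sigma_n\to\Sigma$ in $L^r$ for $r<2$.

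\begin{Lemma}\label{L61}
We have $\bm=\rho\bu$, and $\sqrt{T_k(\rho_n)}\,(\bu_n-\bu)\to0$ in $L^2$ for every $k$.
\end{Lemma}

\begin{proof}
Let $g\in C_0^\infty(\R^3)$. The sequences $g(\bu_n)$ and $\bu_ng(\bu_n)$ are bounded in $L^\infty\cap L^2H^1$, while $\partial_t\rho_n$ and $\partial_t(\rho_n\bu_n)$ are bounded in $L^2H^{-3}$. By \cite[Lemma 5.1]{L}, the product of a sequence of the first kind with $\rho_n$ or $\rho_n\bu_n$ converges to the product of the weak limits. Computing the limit of $\rho_n\bu_ng(\bu_n)$ in two ways gives
$$\bm\,\overline{g(\bu)}=\rho\,\overline{\bu g(\bu)} .$$
Thus the Young measure of $\bu_n$ is carried by $\{v:\rho v=\bm\}$. Hence $\bm=\rho\bu$, and $\bu_n\to\bu$ in measure on $\{\rho>0\}$. On $\{\rho=0\}$ we have $\rho_n\to0$ in $L^1$.

So $T_k(\rho_n)|\bu_n-\bu|^2\to0$ in measure. This sequence is equi-integrable, because $T_k(\rho_n)|\bu_n|^2$ is bounded in $L^\infty L^1\cap L^1L^3\subset L^{5/3}$.
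\end{proof}

In particular \eqref{sysa} holds, and
\begin{equation}\label{conv}
T_k(\rho_n)(\bu_n\otimes\bu_n-\bu\otimes\bu)\to0\quad\text{in }L^1L^{3/2}.
\end{equation}

\subsection{The effective viscous flux}
Once \eqref{unif} is known, the method of \cite{L,FNP,F} can be applied to the truncated equation. We use its formulation by Young measures, as in \cite{LZ,Y}. At each point $(t,x)$ let $X,X'$ be independent random variables distributed according to the Young measure of $\rho_n$. For integers $j\ge1$ put
$$\Theta_j=\Ex|T_j(X)-T_j(X')|^{\gamma+1}.$$
For $k\ge j$ we shall use the elementary inequality
\begin{equation}\label{mono}
(P_k(z)-P_k(z'))(T_j(z)-T_j(z'))\ge|T_j(z)-T_j(z')|^{\gamma+1}.
\end{equation}

\begin{Lemma}\label{L62}
For $0\le\zeta\in C_0^\infty(0,T)$,
$$(\mu+\nu)\iint\zeta\big(\overline{T_j(\rho)\Dv\bu}-\overline{T_j(\rho)}\Dv\bu\big)\ge\frac12\iint\zeta\,\Theta_j .$$
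\end{Lemma}

\begin{proof}
Let $b_n=T_j(\rho_n)$ and $g_n=j\one_{\{\rho_n\ge j\}}\Dv\bu_n$, with weak limits $\bar b$ and $\bar g$. Then $b_n\to\bar b$ in $C_{weak}L^r$ for all finite $r$, and Lemma \ref{L61} gives
\begin{equation}\label{bbar}
D^*\bar b=\bar g .
\end{equation}
Put $\vp_n=\zeta\nabla\Delta^{-1}(b_n-\bar b)$, where $\Delta^{-1}$ annihilates constants. Then $\vp_n\to0$ uniformly, and $\|\vp_n\|_\cX$ is bounded by a constant which does not involve $k$ or $n$.

We claim that, for fixed $k$, the inertial term of $\cM_k^n(\vp_n)$ tends to zero. This is clear for the second integral in \eqref{inertia}. By Lemma \ref{L61} and \eqref{conv}, the first integral differs by $o(1)$ from
$$\iint\zeta\,T_k(\rho_n)\bu\cdot\Big(\sum_{i=1}^3[u_i,\partial_i\nabla\Delta^{-1}](b_n-\bar b)+\nabla\Delta^{-1}(g_n-\bar g)\Big).$$
The commutator maps $L^3$ to $L^2$ with norm at most $C\|\bu(t)\|_{L^6}$. It is compact when $\bu(t)$ is smooth, and so it is compact for almost every $t$. Its contribution therefore vanishes by dominated convergence. In the other term we move $\nabla\Delta^{-1}$ to the first factor. The sequence $\Delta^{-1}\Dv(T_k(\rho_n)\bu)$ converges strongly in $L^2$, again by compactness at each time and dominated convergence, while $g_n-\bar g\rightharpoonup0$. This proves the claim.

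The elastic stress contributes $o(1)$, by the strong convergence of $\Sigma_n$. The artificial part of the truncated pressure is at most $Ck\delta_n\rho_n^{\beta-1}$, which tends to zero in $L^1$. The remaining part $P_k(\rho_n)\le Ck\rho_n^{\gamma-1}$ is equi-integrable. Hence $\cM_k^n(\vp_n)$ converges to the left side of the lemma minus
$$\frac12\iint\zeta\,\Ex\big[(P_k(X)-P_k(X'))(T_j(X)-T_j(X'))\big].$$
We apply \eqref{unif} and \eqref{mono}, and let $k\to\infty$.
\end{proof}

\subsection{The strong convergence of the density}
By the Cauchy--Schwarz and H\"older inequalities, the left side in Lemma \ref{L62} is at most $C\|\zeta\|_\infty(\iint\Theta_j)^{1/(\gamma+1)}$. Letting $\zeta$ increase to $1$, and then using monotone convergence and Jensen's inequality, we get
\begin{equation}\label{osc}
\sup_j\iint\Theta_j\le C,\qquad\iint\Ex|X-\rho|^{\gamma+1}\le C .
\end{equation}

We first show that the limit satisfies \eqref{ren}. Let $b\in C^1$ with $b'=0$ on $[M,\infty)$, and write $\bar b_j$, $\bar g_j$ for the functions in \eqref{bbar}. Since $\bar b_j$ is bounded, the DiPerna--Lions lemma gives
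\begin{equation}\label{renj}
D^*b(\bar b_j)=\big(b(\bar b_j)-\bar b_jb'(\bar b_j)\big)\Dv\bu+b'(\bar b_j)\bar g_j .
\end{equation}
On $\{\bar b_j\le M\}$ we have $\mathbb P(T_j(X')\le2M)\ge\frac12$. For $j\ge4M$ this implies $j^{\gamma+1}\mathbb P(X\ge j)\le C\Theta_j$ on that set. By weak lower semicontinuity and \eqref{osc},
$$\iint_{\{\bar b_j\le M\}}|\bar g_j|\le Cj\Big(\iint_{\{\bar b_j\le M\}}\mathbb P(X\ge j)\Big)^{1/2}\le Cj^{(1-\gamma)/2}.$$
Since $\bar b_j$ increases to $\rho$, letting $j\to\infty$ in \eqref{renj} yields \eqref{ren}.

Next let $L_j(z)=z\log z$ for $z\le j$, and $L_j(z)=z\log j+z-j$ for $z\ge j$. This function is convex, and $zL_j'-L_j=T_j$. By \eqref{sysa} and approximation near $z=0$, it may be used in \eqref{ren}. For almost every $t$ we obtain
\begin{align*}
\int_\Omega\overline{L_j(\rho)}(t)\,dx&=\int_\Omega L_j(\rho_0)\,dx-\int_0^t\!\!\int_\Omega\overline{T_j(\rho)\Dv\bu}\,dx\,ds,\\
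\int_\Omega L_j(\rho)(t)\,dx&\ge\int_\Omega L_j(\rho_0)\,dx-\int_0^t\!\!\int_\Omega T_j(\rho)\Dv\bu\,dx\,ds .
\end{align*}
In the second line we used convexity and the weak continuity of $\rho$ at $t=0$. Subtracting and applying Lemma \ref{L62},
$$\int_\Omega\big(\overline{L_j(\rho)}-L_j(\rho)\big)(t)\,dx\le\int_0^t\!\!\int_\Omega\big(T_j(\rho)-\bar b_j\big)\Dv\bu\,dx\,ds .$$
The function $T_j(\rho)-\bar b_j$ tends to zero almost everywhere. It is bounded by $\Ex|X-\rho|$, which lies in $L^2$ by \eqref{osc}. So the right side tends to zero as $j\to\infty$, and Fatou's lemma gives $\Ex[X\log X]=\rho\log\rho$. By strict convexity $X=\rho$ almost surely. Thus $\rho_n\to\rho$ in $L^r$ for all $r<\gamma$.

\subsection{Proof of Theorem \ref{T1}}
We have proved (1). By Lemma \ref{L61} and \eqref{conv},
$$T_k(\rho_n)\bu_n\to T_k(\rho)\bu\ \text{ in }L^2,\qquad T_k(\rho_n)\bu_n\otimes\bu_n\to T_k(\rho)\bu\otimes\bu\ \text{ in }L^1L^{3/2}.$$
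Comparing \eqref{ren} for $\rho_n$ and for $\rho$, we see that
$$k\one_{\{\rho_n\ge k\}}\Dv\bu_n\rightharpoonup k\one_{\{\rho\ge k\}}\Dv\bu\quad\text{in }L^2 .$$
Also $\one_{\{\rho_n\ge k\}}(\bu_n-\bu)\to0$ in $L^2$, and the truncated pressures converge in $L^1$. Hence $\cM_k^n(\vp)\to\cM_k(\vp)$ for each fixed $\vp\in\cX(J)$. So \eqref{unif} passes to the limit, which gives \eqref{newton} and \eqref{rate}.

Let $\cR$ be the weak-$*$ limit of
$$\rho_n\bu_n\otimes\bu_n-\rho\bu\otimes\bu+(\rho_n^\gamma-\rho^\gamma)I_3+\delta_n\rho_n^\beta I_3 .$$
Then \eqref{defect} holds. By convexity each of the three contributions is positive semidefinite. Their traces enter the limit of the energy with the factors $\frac12$, $\frac1{3(\gamma-1)}$ and $\frac1{3(\beta-1)}$. Lower semicontinuity of the other terms gives the energy inequality in (3).

Finally, $T_k(\rho)\bu\cdot D\vp\to\rho\bu\cdot D\vp$ and $P_k(\rho)\to\rho^\gamma$ in $L^1$ for smooth $\vp$. Subtracting \eqref{defect} from \eqref{newton} and using \eqref{inertia} gives \eqref{flux}. The expression under the limit in \eqref{flux} is bounded by $|\rho\bu||\Dv\bu|\one_{\{\rho\ge k\}}$, so it tends to zero in $L^1_{loc}$ wherever $\rho\bu\in L^2_{loc}$. \qed

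\section{Large-Time Behavior of the Solutions}

We now prove Theorem \ref{T2}. Write $\langle g\rangle=\int_\Omega g\,dx$ and $Q_t=(t,t+1)\times\Omega$. By \eqref{energy},
\begin{equation}\label{lt1}
\iint_{Q_t}\big(|\nabla\bu|^2+|\bh|^2\big)\to0\qquad\text{as }t\to\infty .
\end{equation}

We begin with the velocity. Equation \eqref{defect} gives $\langle\rho\bu\rangle=0$. So, by the energy bound,
$$|\langle T_k(\rho)\bu\rangle|=|\langle(\rho-k)_+\bu\rangle|\le Ck^{(1-\gamma)/2},\qquad|\langle T_k(\rho)\rangle-\bar\rho|\le Ck^{1-\gamma}.$$
For large $k$ the Poincar\'e inequality then gives $|\langle\bu\rangle|\le Ck\|\nabla\bu\|_{L^2(\Omega)}+Ck^{(1-\gamma)/2}$. Letting $t\to\infty$ and then $k\to\infty$, we obtain
\begin{equation}\label{lt2}
\int_t^{t+1}\|\bu\|_{H^1}^2\,ds\to0 .
\end{equation}

For the density, fix $j$ and $0\le\zeta\in C_0^\infty(0,1)$, and apply \eqref{rate} to
$$\vp=\zeta(\cdot-t)\nabla\Delta^{-1}T_j(\rho).$$
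By \eqref{ren} and \eqref{window}, $\|\vp\|_\cX\le C_{j,\zeta}$. For fixed $k$, the inertial and viscous terms tend to zero as $t\to\infty$, by \eqref{lt2}. So does the elastic term, by \eqref{lt1} and $\Dv\Sigma=(\nabla\bd)^\top\bh$. Hence
$$\limsup_{t\to\infty}\iint\zeta(\cdot-t)\,P_k(\rho)\big(T_j(\rho)-\langle T_j(\rho)\rangle\big)\le C_{j,\zeta}k^{-\omega}.$$
By \eqref{mono} and Jensen's inequality, the integral is at least
$$\frac12\iint\zeta(\cdot-t)\,|T_j(\rho)-\langle T_j(\rho)\rangle|^{\gamma+1}.$$
We let $k\to\infty$, let $\zeta$ increase to $1$, and then let $j\to\infty$, using $\langle\rho-T_j(\rho)\rangle\le Cj^{1-\gamma}$. This gives $\iint_{Q_t}|\rho-\bar\rho|\to0$.

To pass from time averages to single times, note that
$$\langle|\rho-\bar\rho|\rangle=2\big(\bar\rho-\langle T_{\bar\rho}(\rho)\rangle\big).$$
By \eqref{ren}, the distributional derivative of this function is bounded by $C\|\nabla\bu\|_{L^2(\Omega)}$. So it tends to zero outside a null set of times. Weak continuity and lower semicontinuity remove the exceptional set. Interpolation with the $L^\gamma$ bound gives $\rho(t)\to\bar\rho$ in $L^r$ for $r<\gamma$.

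Finally, let $t_n\to\infty$. The functions $\bd(t_n+\cdot)$ are bounded in $L^\infty\cap L^\infty H^1\cap L^2H^2$ on $(0,1)$. Their time derivatives $\bh-\bu\cdot\nabla\bd$ tend to zero in $L^{4/3}$ by \eqref{lt1} and \eqref{lt2}. A subsequence therefore converges in $C([0,1];L^2)$ to a function $\bd_s$ independent of time, and \eqref{lt1} gives $\Delta\bd_s=f(\bd_s)$. Since the sequence $t_n$ was arbitrary, Theorem \ref{T2} follows. \qed

\end{document}
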